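\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{prob}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\codim}{\operatorname{codim}}
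\newcommand{\git}{/\!/}

\begin{document}
\title{Multiplicity theorems for induction and restriction of finite reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Pi$ be an irreducible representation of a reductive group over a finite field $\Fq$ of large characteristic. We determine, up to constants independent of $q$ and $\Pi$, the largest multiplicity in its restriction to a reductive subgroup, the number of distinct constituents, and their largest degree. We do the same for induction. The three numbers are of the order of powers of $q$, and the exponents are symplectic invariants of the wave front set of $\Pi$.

In particular, the multiplicities in a restriction are bounded exactly when the subgroup acts coisotropically on the wave front set. For $H$-distinguished representations we obtain over finite fields the criterion and the classification found by Kobayashi for real groups, together with the exact rate of growth whenever the criterion fails.
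\end{abstract}

\section{Introduction}

Kobayashi and T.~Oshima \cite{KO13} characterized the pairs of real reductive groups whose branching multiplicities are uniformly bounded. Kobayashi \cite{K22a} then asked, for an arbitrary pair, which smaller families of representations still admit a bound. He gave the answer for the representations distinguished by a symmetric subgroup, and Kitagawa \cite{Ki21} gave it for a single representation. These criteria involve only complex algebraic geometry and ignore the real form. This article shows that the same geometry governs finite groups of Lie type. There it also gives the order of magnitude of the multiplicities, for every irreducible representation.

Let $G\supset G'$ be connected complex reductive groups. For an irreducible smooth admissible representation $\Pi$ of a real form of $G$, let $m(\Pi|_{G'})$ be the supremum of the multiplicities in its restriction to a real form of $G'$. The two criteria are as follows.

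\smallskip
{\bf Bounded multiplicity} for a symmetric subgroup $H$ \cite[Thm.~1.4]{K22a}: $m(\Pi|_{G'})$ is bounded on the $H$-distinguished $\Pi$ if and only if $G/B_{G/H}$ is $G'$-spherical. Here $B_{G/H}$ is a parabolic subgroup whose Levi factor is the centralizer of a Cartan subspace of $G/H$.

\smallskip
{\bf Bounded multiplicity} for one representation \cite[Thm.~1.1]{Ki21}: $m(\Pi|_{G'})$ is finite if and only if $G'$ acts coisotropically on the nilpotent orbit attached to the annihilator of $\Pi$.

\smallskip
We now pass to finite fields. The complex groups under discussion and their inclusions can be defined over a ring $R$ of $S$-integers in a number field, and we fix such a model. An \emph{$\Fq$-form} consists of the reduction along a homomorphism $R\to\overline{\mathbb F}_p$, together with $\Fq$-structures on the reduced groups that are compatible with the inclusions. Twisted forms are allowed. We keep the same letters for the reduced groups and write $F$ for the Frobenius.

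\emph{Throughout the article, $p$ exceeds a bound $p_0$.} We write $A\ll B$ if $|A|\le CB$, and $A\asymp B$ if $A\ll B$ and $B\ll A$. The bound $p_0$ and the constants $C$ depend only on the fixed model. They do not depend on $p$, $q$, $F$ or the representations. The word ``bounded'' is used in the same sense.

For a complex representation $M$ of a finite group, we set
\begin{align*}
m(M)&:=\text{the largest multiplicity of an irreducible constituent},\\
k(M)&:=\text{the number of inequivalent irreducible constituents},\\
b(M)&:=\text{the largest degree of an irreducible constituent}.
\end{align*}
The counterpart of \cite[Problems 1.1 and 1.2]{K22a} is the following.

\begin{prob}\label{q:main}
Find the order of magnitude of $m(\Pi|_{G'^F})$ for $\Pi\in\Irr(G^F)$. For which families of $\Pi$ is it bounded independently of $q$?
\end{prob}

The role of the annihilator is played by Kawanaka's \emph{wave front set} $\OO(\Pi)$, see Fact \ref{fact:wf}. It is a nilpotent coadjoint orbit, which we identify with the corresponding complex orbit.

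\begin{definition}[exponents]\label{def:exp}
Let $\cX$ be an irreducible symplectic variety with a Hamiltonian action of a connected complex reductive group $G$, and let $\mu\colon\cX\to\fg^*$ be the moment map. The \emph{exponents} $(c,r,d)$ of the action are defined at a general point $x$ by
\[
\dim G\cdot\mu(x)=2d,\qquad \dim G\cdot x=2d+r,\qquad \dim\cX=2(c+r+d).
\]
\end{definition}

The numbers $2c$ and $r$ are known as the corank and the defect, and $c=0$ means that the action is coisotropic. For the cotangent bundle of a smooth $G$-variety, $r$ is the rank of the variety and $c$ is its \emph{complexity}, the least codimension of an orbit of a Borel subgroup \cite{Kn90}.

Our answer to Problem \ref{q:main} is the following.

\begin{theorem}[Restriction]\label{thm:rest}
Let $\Pi\in\Irr(G^F)$, and let $(c,r,d)$ be the exponents of the action of $G'$ on $\OO(\Pi)$. Then
\[
m(\Pi|_{G'^F})\asymp q^{c},\qquad k(\Pi|_{G'^F})\asymp q^{r},\qquad b(\Pi|_{G'^F})\asymp q^{d}.
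\]
Thus the multiplicities are bounded if $G'$ acts coisotropically on $\OO(\Pi)$, and otherwise one of them is $\gg q$.
\end{theorem}

Next let $H$ be a reductive subgroup of $G$, not necessarily connected or symmetric. We write $\Irr(G^F)_H$ for the set of irreducible representations having a nonzero $H^F$-fixed vector. A general element of $\fh^\perp\subset\fg^*$ is semisimple \cite{Kn90}. Let $Q_{G/H}$ be a parabolic subgroup that has its centralizer as a Levi factor. For a symmetric pair one may take $Q_{G/H}=B_{G/H}$.

\begin{theorem}[Distinguished representations]\label{thm:dist}
Let $c$ be the complexity of the $G'$-variety $G/Q_{G/H}$. Then
\[
\max_{\Pi\in\Irr(G^F)_H} m(\Pi|_{G'^F})\asymp q^{c}.
\]
In particular, this maximum is bounded if and only if $G/Q_{G/H}$ is $G'$-spherical.
\end{theorem}

\begin{theorem}[Tensor product]\label{thm:tensor}
For $\Pi_1,\Pi_2\in\Irr(G^F)$ one has $m(\Pi_1\otimes\Pi_2)\asymp q^c$, where $2c$ is the corank of the diagonal action on $\OO(\Pi_1)\times\OO(\Pi_2)$. The maximum over $\Pi_j\in\Irr(G^F)_{H_j}$ is $\asymp q^{c'}$, where $c'$ is the complexity of $G/Q_{G/H_1}\times G/Q_{G/H_2}$ under the diagonal action.
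\end{theorem}

These results follow from one theorem, which treats induction and restriction together. Let $G_1\supset H\subset G_2$ be connected reductive groups. To a nilpotent orbit $\OO\subset\fg_1^*$ we attach the Hamiltonian $G_2$-variety
\begin{equation}\label{eq:X}
\cX(\OO):=G_2\times_H\{(\xi,\zeta)\in\OO\times\fg_2^*:\ \xi|_\fh=\zeta|_\fh\},\qquad \mu[g,\xi,\zeta]=g\cdot\zeta .
\end{equation}
It equals $\OO$ when $H=G_2$, and $T^*(G_2/H)$ when $\OO=\{0\}$.

\begin{theorem}[Induction and restriction]\label{thm:main}
Let $\Pi\in\Irr(G_1^F)$, and let $(c,r,d)$ be the exponents of $\cX(\OO(\Pi))$. Then $M:=\Ind_{H^F}^{G_2^F}(\Pi|_{H^F})$ satisfies
\[
m(M)\asymp q^c,\qquad k(M)\asymp q^r,\qquad b(M)\asymp q^d .
\]
Moreover, there is $\varepsilon>0$, depending only on the model, such that at least $\varepsilon q^r$ constituents of $M$ have both multiplicity $\ge\varepsilon q^c$ and degree $\ge\varepsilon q^d$.
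\end{theorem}

Some special cases were known. Reeder \cite{R07} bounded the growth of multiplicities between Deligne--Lusztig characters of $G^F$ and $G'^F$ by the complexity of the full flag variety. This corresponds to the regular orbit in Theorem \ref{thm:rest}. Aizenbud and Avni \cite{AiA19} in type $A$, and Shechter \cite{Sh19} in general, bounded the multiplicities in permutation representations on spherical varieties. They allow non-reductive stabilizers, which we do not. Tensor products for $GL_n(\Fq)$ have been studied through quiver varieties \cite{HLR11,Le13}. For restriction to unipotent subgroups, see the recent papers \cite{LP26,LW26}. For a general pair, we know of no earlier upper bound that improves when $\Pi$ is small, and of no sharp lower bound valid for every irreducible $\Pi$.

The difficulty with a lower bound is that leading terms in character sums may cancel. We get around it by the inequality
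\begin{equation}\label{eq:key}
q^{c+r+d}\asymp\dim M\le m(M)\,k(M)\,b(M),
\end{equation}
which shows that the three upper bounds force the three lower bounds. For upper bounds we may replace $\Pi$ by a larger class function that is a combination of Deligne--Lusztig characters. We then descend to centralizers of semisimple elements, as in \cite{R07}, and expand in Fourier transforms of nilpotent orbits, as in \cite{Lu92,BM97}. On the Lie algebra, multiplicities become weighted counts of points in fibres of $\mu$. A M\"obius inversion on a maximal torus carries both their size and their support back to the group.

The geometric input says that \emph{every} fibre of $\mu$ is controlled by the exponent $c$, which is defined at a general point. We write $G_s$ for the connected centralizer of $s$ in $G$.

\begin{theorem}\label{thm:geom}
Let $G=G_2$, and let $(c,r,d)$ be the exponents of $\cX(\OO)$. Let $\OO'\subset\overline{\OO}$ be a nilpotent orbit, $s\in G$ a semisimple element, and $\Sigma$ a connected component of the fixed point set $\cX(\OO')^s$. Then, for every $\zeta\in\fg_s^*$,
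\[
\dim\bigl(\Sigma\cap\mu^{-1}(\zeta)\bigr)\le\tfrac12\bigl(\dim\Sigma-\dim G_s\cdot\zeta\bigr)+c .
\]
\end{theorem}

For $\OO=\{0\}$ and $s=1$ this is a form of Vinberg's theorem on the modality of Borel actions \cite{V86}. Aizenbud and Gourevitch \cite{AG24} used the dimensions of such fibres as a hypothesis for finite multiplicities of real groups. A related Lagrangian property for smooth coisotropic varieties was conjectured in \cite{FGT25}. One step of our proof, Lemma \ref{lem:losev}, follows from Losev's equidimensionality theorem \cite{Lo09}; we include a short argument for it.

\bigskip\noindent
{\bf Organization of the paper}\newline
Section \ref{sec:prelim} states the results from character theory that we use. Section \ref{sec:geom} proves Theorem \ref{thm:geom}. Upper bounds are obtained for the Lie algebra in Section \ref{sec:lie} and are transferred to the group in Section \ref{sec:group}. Theorems \ref{thm:rest}--\ref{thm:main} are proved in Section \ref{sec:proof}, and Section \ref{sec:ex} gives examples.

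\section{Preliminaries on characters}\label{sec:prelim}

In this section $G$ is any connected reductive group over $\overline{\mathbb F}_p$ of bounded dimension, with Frobenius $F$. We write $\nu_G$ for the number of positive roots and fix a nontrivial additive character $\psi$ of $\Fq$.

\subsection{Large characteristic}\label{subsec:large}

For large $p$, the nilpotent orbits and their closures are the reductions of the complex ones, adjoint orbit maps are separable, and the Jacobson--Morozov theorem holds over $\Fq$. The exponential identifies nilpotent elements with unipotent elements, compatibly with $F$ and with our inclusions. We identify $\fg$ with $\fg^*$ by a nondegenerate invariant form over $\Fq$ when convenient. For semisimple $s$, we identify $\fg_s^*$ with the $s$-fixed part of $\fg^*$. Since $q\ge p$, the number $q$ is large as well.

We use two standard principles.
\begin{itemize}
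\item[(S)] A constructible condition over $R$ that holds in characteristic zero holds for large $p$. This covers inequalities between dimensions in algebraic families, such as Theorem \ref{thm:geom}.
\item[(C)] If $V$ is an $F$-stable member of a fixed family of varieties over $R$, then $|V^F|\ll q^{\dim V}$. This follows from the trace formula, Deligne's bounds, and the boundedness of Betti numbers in a family. Also $|G^F|\asymp q^{\dim G}$.
\end{itemize}

\subsection{Deligne--Lusztig characters and the Fourier transform}

Let $T$ be an $F$-stable maximal torus. We regard the Green function $Q_T^G$, which is integer valued, as a function on the nilpotent elements of $\fg^F$. Let $s\in G^F$ and $\sigma\in\fg^F$ be semisimple, and let $X$ be a nilpotent element of $\fg_s^F$ or $\fg_\sigma^F$, respectively. For a character $\theta$ of $T^F$ and a function $\chi$ on $\ft^F$, one has
\begin{align}
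R_T^G(\theta)(s\exp X)&=\frac1{|G_s^F|}\sum_{x\in G^F,\ x^{-1}sx\in T}\theta(x^{-1}sx)\,Q^{G_s}_{xTx^{-1}}(X),\label{eq:DL}\\
R_\ft^\fg(\chi)(\sigma+X)&=\frac1{|G_\sigma^F|}\sum_{x\in G^F,\ x^{-1}\cdot\sigma\in\ft}\chi(x^{-1}\cdot\sigma)\,Q^{G_\sigma}_{xTx^{-1}}(X).\label{eq:DLlie}
\end{align}
The first line is \cite[Thm.~4.2]{DL76}, and the second is a definition. Let $\Theta$ be a class function on $G^F$ and $\Phi$ an invariant function on $\fg^F$. Summing over Jordan decompositions gives
\begin{align}
\langle\Theta,R_T^G(\theta)\rangle&=\sum_{s\in T^F}\frac{\overline{\theta(s)}}{|G_s^F|}\sum_X\Theta(s\exp X)\,Q_T^{G_s}(X),\label{eq:unf}\\
\frac1{|G^F|}\sum_{Z\in\fg^F}\Phi(Z)\overline{R_\ft^\fg(\chi)(Z)}&=\sum_{\sigma\in\ft^F}\frac{\overline{\chi(\sigma)}}{|G_\sigma^F|}\sum_X\Phi(\sigma+X)\,Q_T^{G_\sigma}(X).\label{eq:unflie}
\end{align}

For $\eta\in\ft^F$, put $\psi_\eta:=\psi(\langle\eta,\cdot\rangle)$ and $D_\eta:=R_\ft^\fg(\delta_\eta)$, where $\delta_\eta$ is the indicator function of $\eta$. Thus $D_0=Q_T^G$, extended by zero.

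\begin{fact}[{\cite{Sp76,Kz77}, see also \cite{Le05}}]\label{fact:springer}
\begin{enumerate}
\item[{\rm(1)}] $Q_T^G(X)\ll q^{\nu_G-\frac12\dim G\cdot X}$.
\item[{\rm(2)}] With a sign depending only on $G$ and $T$,
\[
R_\ft^\fg(\psi_\eta)(Z)=\pm q^{-\nu_G}\sum_{\zeta\in\fg^F}D_\eta(\zeta)\,\psi(\langle\zeta,Z\rangle)\qquad(Z\in\fg^F).
\]
\end{enumerate}
\end{fact}

The exponent in (1) is the dimension of the Springer fibre. Statement (2) says that $R_\ft^\fg$ commutes with the Fourier transform. By \eqref{eq:DLlie}, $D_\eta(\zeta)$ vanishes unless the semisimple part of $\zeta$ is conjugate to $\eta$. Applying (1) to $G_\eta$ gives
\begin{equation}\label{eq:Deta}
D_\eta(\zeta)\ll q^{\nu_G-\frac12\dim G\cdot\zeta}.
\end{equation}

\subsection{Wave front sets and uniform majorants}

Let $e\in\fg^F$ be nilpotent. Choose a rational $\mathfrak{sl}_2$-triple containing $e$, with cocharacter $\gamma$ and grading $\fg=\bigoplus\fg(i)$ normalized by $e\in\fg(-2)$. Put $U_e:=\exp\fg(\ge2)$ and $\psi_e(\exp X):=\psi(\langle e,X\rangle)$. The character $\Gamma_e:=\Ind_{U_e^F}^{G^F}\psi_e$ is a positive multiple of the generalized Gelfand--Graev character of \cite{Ka85}.

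The elements that agree with $e$ as linear forms on $\fg(\ge2)$ make up the affine space $e+\fg(\ge-1)$. It has two properties.
\begin{itemize}
\item[(A1)] For each of its points $\zeta$, one has $t^2\gamma(t)\cdot\zeta\to e$ as $t\to0$.
\item[(A2)] It meets $G\cdot e$ in a single free orbit of $\exp\fg(\ge1)$, see \cite[Lem.~2.1]{GG02}.
\end{itemize}

A class function is \emph{uniform} if it is a linear combination of the $R_T^G(\theta)$. The geometric conjugacy classes of pairs $(T,\theta)$ partition $\Irr(G^F)$ into Lusztig series. Each class contains a bounded number of $G^F$-classes of pairs, and each series has bounded size \cite[\S6]{DL76}.

\begin{fact}\label{fact:wf}
\begin{enumerate}
\item[{\rm(1)}] For $\Pi\in\Irr(G^F)$ there is a unique $F$-stable nilpotent orbit $\OO(\Pi)$ such that $\Pi$ occurs in $\Gamma_e$ for some $e\in\OO(\Pi)^F$, and occurs in no $\Gamma_e$ with $e\notin\overline{\OO(\Pi)}$.
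\item[{\rm(2)}] $\Pi(1)\asymp q^{\frac12\dim\OO(\Pi)}$.
\item[{\rm(3)}] Suppose that the centre of $G$ is connected. Then each Lusztig series is a disjoint union of families, and $\OO(\Pi)$ is constant on each family. The space of uniform functions is the direct sum of its intersections with the spans of the families.
\end{enumerate}
\end{fact}

For (1), see \cite[Thm.~11.2]{Lu92}, \cite{AcA07} and \cite[\S\S14--15]{T16}. The orbit $\OO(\Pi)$ is the unipotent support of the Alvis--Curtis dual of $\Pi$, so (2) is the dual form of the degree formula in \cite{Lu92,GM00}. For (3), see \cite[Thm.~4.23]{Lu84} and \cite[\S11]{Lu92}.

\begin{lemma}[Uniform majorant]\label{lem:major}
For $\Pi\in\Irr(G^F)$ there is a class function
\[
\Psi=\sum_j\kappa_j\,R_{T_j}^G(\theta_j)
\]
with the following properties.
\begin{enumerate}
\item[{\rm(1)}] The number of terms and the $|\kappa_j|$ are bounded. All pairs $(T_j,\theta_j)$ belong to the geometric conjugacy class attached to $\Pi$.
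\item[{\rm(2)}] $\Psi-\Pi$ is a linear combination, with non-negative coefficients, of irreducible characters with wave front set $\OO(\Pi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that the centre is connected. Put $\Psi:=\Pi(1)^{-1}\sum\Pi'(1)\Pi'$, where $\Pi'$ runs over the family of $\Pi$. The regular character is uniform \cite[Prop.~7.5]{DL76}. By Fact \ref{fact:wf} (3), $\Psi$ is uniform and satisfies (2). Its norm is bounded by Fact \ref{fact:wf} (2). The $R_T^G(\theta)$ attached to non-conjugate pairs are orthogonal and have norm at least $1$. This gives (1).

In general, embed $G$ in $\widetilde G:=G\times_{Z(G)}T$, which has connected centre and the same derived group. Choose $\widetilde\Pi\in\Irr(\widetilde G^F)$ above $\Pi$, and restrict its majorant to $G^F$. Deligne--Lusztig characters restrict to Deligne--Lusztig characters, and geometric conjugacy is preserved. The character $\Gamma_e$ for $\widetilde G$ is induced from that for $G$, and the two groups have the same nilpotent orbits. By Clifford theory, restriction therefore preserves wave front sets.
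\end{proof}

\section{Dimension estimate for moment maps}\label{sec:geom}

In this section we work over $\CC$. From now until the end of the proof of Theorem \ref{thm:main}, we write $G$ for $G_2$.

\subsection{The ambient variety}

Define $\cY$ as in \eqref{eq:X}, with the nilpotent cone $\mathcal N\subset\fg_1^*$ in place of $\OO$. It is the Hamiltonian reduction of $T^*G\times\mathcal N$ by the free action of $H$. Hence $\cY$ is an affine Poisson $G$-variety, and its symplectic leaves are the finitely many $\cX(\OO')$. We write $\omega$ for the symplectic form on any leaf.

Fix $\cX=\cX(\OO)$, with exponents $(c,r,d)$. Its closure $\overline\cX$ is the union of the $\cX(\OO')$ with $\OO'\subset\overline\OO$. For $Z\in\fg$ and a vector $u$ tangent to the leaf at $x$, we have
\begin{equation}\label{eq:moment}
\omega(Z\cdot x,u)=\langle d\mu(u),Z\rangle .
\end{equation}
Thus $\ker d\mu_x$ is the $\omega$-orthogonal of $\fg\cdot x$. At a general point of $\cX$, the form $\omega$ has rank $2c$ on this kernel, and $d\mu$ has rank $2d+r$. Each fibre of $\fg^*\to\fg^*\git G$ is a finite union of orbits. Therefore:
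\begin{equation}\label{eq:image}
\parbox{0.82\textwidth}{the orbits in $\overline{\mu(\cX)}$ have dimension at most $2d$, and the image of $\overline{\mu(\cX)}$ in $\fg^*\git G$ has dimension $r$.}
\end{equation}

\subsection{Preliminary lemmas}

\begin{lemma}\label{lem:limit}
Let $\lambda$ be a one-parameter subgroup of $G$, and $V$ a smooth irreducible subvariety of a leaf. Suppose that $\ell(v):=\lim_{t\to0}\lambda(t)v$ exists for all $v\in V$, and that $\ell(V)$ lies in one leaf. Then $\omega|_V=\ell^*\omega$.
\end{lemma}

\begin{proof}
Replace $\mathcal N$ by its Springer resolution $T^*\mathcal B$ in the definition of $\cY$. This gives a smooth symplectic $G$-variety $(\widetilde\cY,\widetilde\omega)$ with a proper surjective equivariant map $\rho\colon\widetilde\cY\to\cY$. We claim that
\begin{equation}\label{eq:pull}
a^*\widetilde\omega=(\rho a)^*\omega
\end{equation}
for every morphism $a$ from a smooth variety to $\widetilde\cY$ such that $\rho a$ takes values in one leaf.

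Both forms come from the same reduction, so it suffices to check this for $T^*\mathcal B\to\mathcal N$. Locally in the classical topology, write $a(w)=g(w)a'(w)$, where $g(w)\in G_1$ and $a'$ takes values in a single Springer fibre. The moment map identity gives $a^*\widetilde\omega=(\rho a)^*\omega+a'^*\widetilde\omega$. The last term vanishes. Indeed, on a resolution of any closed subvariety of the fibre, $\widetilde\omega$ is an exact holomorphic $2$-form on a projective manifold, and so is zero. This proves the claim.

Choose a smooth irreducible $W\subset\widetilde\cY$ that maps dominantly to $V$. The composite of $(t,w)\mapsto\lambda(t)w$ with $\rho$ extends from $\CC^\times\times W$ to $\CC\times W$. Since $\rho$ is proper, the map itself extends over the generic point of $\{0\}\times W$. After shrinking $W$, we obtain a morphism $(t,w)\mapsto a_t(w)$ on $\CC\times W$. The form $a_t^*\widetilde\omega$ is independent of $t\ne0$, hence of all $t$. Now apply \eqref{eq:pull} to $a_1$ and $a_0$.
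\end{proof}

Let $\varpi\colon\cY\to\cY\git G$ be the quotient map.

\begin{lemma}[{cf.~\cite{Lo09}}]\label{lem:losev}
For every fibre $E$ of $\fg^*\to\fg^*\git G$, one has
\[
\dim\varpi\bigl(\overline\cX\cap\mu^{-1}(E)\bigr)\le2c.
\]
\end{lemma}

\begin{proof}
Every point of this image comes from a closed orbit in $\overline\cX\cap\mu^{-1}(E)$. The points with closed orbit form a constructible set, and $E$ has finitely many orbits. So it suffices to bound $\dim\varpi(V)$ when $V\subset\overline\cX$ is smooth and irreducible, lies in one leaf and in one fibre of $\mu$, and consists of points with closed orbit.

Let $v\in V$ be a general point. Its stabilizer $A$ is reductive. Put $K:=\ker d\mu_v$, taken in the tangent space of the leaf, so that $T_vV\subset K$. Let $f_1,\dots,f_n$ generate $\CC[\cY]^G$.

The Hamiltonian vectors of the $f_i$ at $v$ span $K^A$. They clearly lie in $K^A$. Conversely, let $I$ be the ideal of the closed orbit $Gv$. The Reynolds operator shows that $I^G$ maps onto $(I/I^2)^G$, which is the space of $A$-invariants in the fibre of $I/I^2$ at $v$. This fibre maps onto the conormal space of $Gv$ in the leaf, which $\omega$ identifies with $K$. Since $A$ is reductive, the invariants map onto $K^A$.

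It follows that $\dim\varpi(V)$ is the rank of the pairing $\omega\colon T_vV\times K^A\to\CC$. This is at most the rank on $K\times K^A$. By projecting $K$ equivariantly onto $K^A$, we see that the latter equals the rank of $\omega$ on $K^A$, that is, the rank of the matrix $(\{f_i,f_j\}(v))$.

The entries of this matrix are regular functions on $\overline\cX$. So its rank at $v$ is at most its rank at a general point $x\in\cX$. There the Hamiltonian vectors lie in $\ker d\mu_x$, on which $\omega$ has rank $2c$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:geom}}

The component $\Sigma$ is a symplectic submanifold of its leaf. It is stable under $G_s$, and $\mu(\Sigma)\subset\fg_s^*$. Fix a Borel subgroup $B$ of $G_s$ and a maximal torus $T\subset B$. For $\eta\in\ft^*$, let $\eta+\fb^\perp\subset\fg_s^*$ be the $B$-stable affine space of forms that equal $\eta$ on $\ft$ and vanish on $[\fb,\fb]$. By \cite[Thm.~3.3.7]{CG97}, its intersection with a coadjoint orbit of $G_s$ is empty or Lagrangian in that orbit.

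Let $V$ be an irreducible component of $\Sigma\cap\mu^{-1}(\eta+\fb^\perp)$. We shall show that
\begin{equation}\label{eq:rank}
\text{$\omega$ has rank at most $2c$ on $V$.}
\end{equation}
This implies $\dim V\le\frac12\dim\Sigma+c$ by linear algebra, and the theorem follows. Indeed, choose $\eta$ such that $G_s\cdot\zeta$ meets $\eta+\fb^\perp$. The inverse image in $\Sigma$ of this intersection has dimension $\frac12\dim G_s\cdot\zeta+\dim(\Sigma\cap\mu^{-1}(\zeta))$.

\smallskip\noindent
{\bf Step 1.} \emph{Reduction to an attracting set.}
For a one-parameter subgroup $\lambda$ of $T$, let $V_\lambda$ be the constructible set of $v\in V$ such that $\lim_{t\to0}\lambda(t)v$ exists in $\cY$ and has a closed $G_s$-orbit.

Let $v\in V$. By the Hilbert--Mumford criterion \cite[Thm.~1.4]{Ke78}, there are $\lambda$ and $g\in G_s$ such that $\lambda(t)g^{-1}v$ tends to a point with closed orbit. The coset $gP_\lambda$ is all that matters here, where $P_\lambda\subset G_s$ is the parabolic subgroup defined by $\lambda$. By the Bruhat decomposition we may take $g=bw$, with $b\in B$ and $w$ normalizing $T$. Since $V$ is $B$-stable, $b^{-1}v\in V_{w\lambda}$.

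Thus $V$ is the countable union of the sets $B\cdot V_\lambda$. So there are $\lambda$ and a smooth irreducible $V'\subset V_\lambda$ such that $B\cdot V'$ is dense in $V$. At a general point $v\in V'$, one has $T_vV=\fb\cdot v+T_vV'$. By \eqref{eq:moment}, $\fb\cdot v$ is $\omega$-orthogonal to $T_vV$. Hence $\omega$ has the same generic rank on $V$ and on $V'$.

\smallskip\noindent
{\bf Step 2.} \emph{Passage to the limit.}
Shrink $V'$ so that the limit map is a smooth surjection onto a smooth variety $V_0$, where $V_0$ lies in one leaf and $\mu(V_0)$ lies in one coadjoint $G_s$-orbit. By Lemma \ref{lem:limit}, $\omega$ has the same generic rank on $V'$ and on $V_0$. Note that $V_0\subset\overline\cX^{\,s}$ and $\mu(V_0)\subset\eta+\fb^\perp$, and that the points of $V_0$ have closed $G_s$-orbits.

\smallskip\noindent
{\bf Step 3.} \emph{Closed orbits.}
Let $\varpi_s\colon\cY^s\to\cY^s\git G_s$ be the quotient map. Each fibre of $\varpi_s|_{V_0}$ lies in a single $G_s$-orbit. So at a general point $v\in V_0$, a vector $u\in T_vV_0$ killed by $d\varpi_s$ has the form $Z\cdot v$ with $Z\in\fg_s$.

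For $u'\in T_vV_0$, formula \eqref{eq:moment} shows that $\omega(u,u')$ is, up to sign, the Kirillov--Kostant pairing of $d\mu(u)$ and $d\mu(u')$. It vanishes because $\mu(V_0)$ is isotropic. Hence the rank of $\omega$ on $V_0$ is at most $\dim\varpi_s(V_0)$.

By Luna's theorem \cite{Ln75}, the map $\cY^s\git G_s\to\cY\git G$ is finite, so $\dim\varpi_s(V_0)=\dim\varpi(V_0)$. The set $\eta+\fb^\perp$ lies in one fibre of $\fg^*\to\fg^*\git G$. Lemma \ref{lem:losev} now gives \eqref{eq:rank}. \qed

\begin{corollary}\label{cor:mono}
Let $\OO'\subset\overline\OO$, and let $(c',r',d')$ be the exponents of $\cX(\OO')$. Then $c'\le c$.
\end{corollary}

\begin{proof}
A general nonempty fibre of $\mu$ on $\cX(\OO')$ has dimension $2c'+r'$. Theorem \ref{thm:geom} with $s=1$ bounds this by $c'+r'+c$.
\end{proof}

\section{Multiplicity results for the Lie algebra}\label{sec:lie}

We return to an $\Fq$-form of $G_1\supset H\subset G$. Fix $\Pi\in\Irr(G_1^F)$, and put $\OO:=\OO(\Pi)$ and $\cX:=\cX(\OO)$. By principle (S), Theorem \ref{thm:geom} and \eqref{eq:image} hold in characteristic $p$, with the complex exponents $(c,r,d)$.

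Let $\Psi=\sum\kappa_jR_{T_j}^{G_1}(\theta_j)$ be the majorant of $\Pi$ given by Lemma \ref{lem:major}, and set
\[
\Theta:=\Ind_{H^F}^{G^F}(\Psi|_{H^F}).
\]
Then $\Theta$ minus the character of $M$ is a non-negative combination of irreducible characters.

\subsection{Local expansion of $\Psi$}

Let $L\subset G_1$ be an $F$-stable connected reductive subgroup of maximal rank. For a central element $z\in L^F$ and a nilpotent $X\in\fl^F$, put
\begin{equation}\label{eq:PsiL}
\Psi_L(z,X):=\sum_j\frac{\kappa_j}{|L^F|}\sum_{x\in G_1^F,\ xT_jx^{-1}\subset L}\theta_j(x^{-1}zx)\,Q^L_{xT_jx^{-1}}(X).
\end{equation}
The inner sum has $\ll|L^F|$ terms, because the Weyl groups and the number of rational classes of maximal tori in $L$ are bounded.

For semisimple $s\in G_1^F$, we define an invariant function $\varphi_s$ on the whole of $\fg_{1,s}^F$. In \eqref{eq:PsiL} take $L=G_{1,s}$ and $z=s$, and replace each Green function $Q_T^L$ by $R_\ft^\fl(1)$.

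Let $\sigma\in\fg_{1,s}^F$ be semisimple. A maximal torus of $G_1$ lies in $(G_{1,s})_\sigma$ exactly when it contains $s$ and its Lie algebra contains $\sigma$. So \eqref{eq:DL} and \eqref{eq:DLlie} give, for nilpotent $X$ in the relevant centralizer,
\begin{equation}\label{eq:phis}
\varphi_s(X)=\Psi(s\exp X),\qquad \varphi_s(\sigma+X)=\Psi_{(G_{1,s})_\sigma}(s,X).
\end{equation}

\begin{proposition}\label{prop:w}
One has $\varphi_s(Z)=\sum_{\xi\in(\fg_{1,s}^*)^F}w_s(\xi)\,\psi(\langle\xi,Z\rangle)$, where $w_s$ is supported in $\overline\OO$ and
\[
w_s(\xi)\ll q^{-\frac12\dim G_{1,s}\cdot\xi}.
\]
\end{proposition}

\begin{proof}
Write $K:=G_{1,s}$. By Fact \ref{fact:springer} (2) with $\eta=0$, the function $w_s$ is a bounded combination of the functions $q^{-\nu_K}Q_T^K$. So it is $K^F$-invariant and supported on nilpotent elements, and Fact \ref{fact:springer} (1) gives the bound.

Suppose that $w_s(e)\ne0$ for some $e\notin\overline\OO$, and choose such an $e$ with $\dim K\cdot e$ maximal. Take the $\mathfrak{sl}_2$-triple for $e$ inside $\fk$. Then $s$ preserves the subgroup $U_e\subset G_1$ and its character $\psi_e$. By Fact \ref{fact:wf} (1), the element $\sum_{u\in U_e^F}\overline{\psi_e(u)}\,u$ of the group algebra kills every constituent of $\Psi$. Hence
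\[
\sum_{u\in U_e^F}\Psi(su)\overline{\psi_e(u)}=0 .
\]

The order of $s$ is prime to $p$. So the semisimple part of any element of $sU_e^F$ is $U_e^F$-conjugate to $s$. The summand is invariant under conjugation of $su$ by $U_e^F$. The sum is therefore a positive multiple of the same sum over the centralizer of $s$ in $U_e^F$, which is $\exp\fk(\ge2)^F$. By \eqref{eq:phis} and orthogonality of characters,
\begin{equation}\label{eq:slice}
\sum_{\xi\in(e+\fk(\ge-1))^F}w_s(\xi)=0 .
\end{equation}

Let $\xi$ contribute to this sum. It is nilpotent, so (A1) gives $e\in\overline{K\cdot\xi}$. Thus $\xi\notin\overline\OO$, and maximality forces $\xi\in K\cdot e$. By (A2), $\xi$ is conjugate to $e$ under $\exp\fk(\ge1)^F$. The sum \eqref{eq:slice} is then a positive multiple of $w_s(e)$, a contradiction.
\end{proof}

\subsection{Local expansion of $\Theta$}

Since $H$ is connected, $(G/H)^F=G^F/H^F$. For a coset represented by $y\in G^F$, write $s_y:=y^{-1}sy$ and $Z_y:=y^{-1}\cdot Z$. For semisimple $s\in G^F$, we define a $G_s^F$-invariant function on $\fg_s^F$ by
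\begin{equation}\label{eq:Phis}
\Phi_s(Z):=\sum_{y\in G^F/H^F,\ s_y\in H,\ Z_y\in\fh}\varphi_{s_y}(Z_y).
\end{equation}
An element lies in $H$ exactly when both of its Jordan components do. So the formula for induced characters and \eqref{eq:phis} give
\begin{equation}\label{eq:PhiTheta}
\Phi_s(X)=\Theta(s\exp X)\qquad\text{for nilpotent }X\in\fg_s^F .
\end{equation}

\begin{proposition}\label{prop:W}
One has $\Phi_s(Z)=\sum_{\zeta\in(\fg_s^*)^F}W_s(\zeta)\,\psi(\langle\zeta,Z\rangle)$, where $W_s$ is supported in $\mu(\overline\cX)$ and
\[
W_s(\zeta)\ll q^{\,c-\frac12\dim G_s\cdot\zeta}.
\]
\end{proposition}

\begin{proof}
Fix $y$ with $s_y\in H$, and put $n_y:=\dim\fg_{s_y}-\dim\fh_{s_y}$. Let $\xi\in(\fg_{1,s_y}^*)^F$ and $Z'\in\fg_{s_y}^F$. Sum $\psi(\langle\zeta',Z'\rangle)$ over all $\zeta'\in(\fg_{s_y}^*)^F$ with $\zeta'|_\fh=\xi|_\fh$. The result is $q^{n_y}\psi(\langle\xi,Z'\rangle)$ if $Z'\in\fh$, and is zero otherwise.

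The triples $[y,\xi,\zeta']$ with $\xi\in\overline\OO$ are exactly the rational points of $\overline\cX$ fixed by $s$. So Proposition \ref{prop:w} gives the required expansion, with
\[
W_s(\zeta)=\sum_{x=[y,\xi,\zeta']\in(\overline\cX^{\,s})^F,\ \mu(x)=\zeta}q^{-n_y}\,w_{s_y}(\xi).
\]

Let $x=[y,\xi,\zeta']$, and let $N(x)$ be the dimension at $x$ of the $s$-fixed locus in its leaf. This locus is smooth, and its tangent space shows that
\[
N(x)=2n_y+\dim G_{1,s_y}\cdot\xi .
\]
The term of $x$ is therefore $\ll q^{-N(x)/2}$. By Theorem \ref{thm:geom}, the points of $\overline\cX^{\,s}\cap\mu^{-1}(\zeta)$ in a given leaf with $N(x)=N$ form a variety of dimension at most $\frac12(N-\dim G_s\cdot\zeta)+c$. Principle (C) gives the bound.
\end{proof}

\subsection{Estimate on a Cartan subalgebra}

Fix an $F$-stable maximal torus $T\subset G$. For $s\in T^F$, $\sigma\in\ft^F$ and $\eta\in(\ft^*)^F$, put $L:=(G_s)_\sigma$ and
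\begin{equation}\label{eq:as}
a_s(\sigma):=\frac{|T^F|}{|L^F|}\sum_{X}\Phi_s(\sigma+X)\,Q_T^L(X),\qquad
\widehat a_s(\eta):=\frac1{|\ft^F|}\sum_{\sigma}a_s(\sigma)\overline{\psi_\eta(\sigma)},
\end{equation}
where $X$ runs over the nilpotent elements of $\fl^F$. By \eqref{eq:unf} and \eqref{eq:PhiTheta},
\begin{equation}\label{eq:pair}
\langle\Theta,R_T^G(\theta)\rangle=\frac1{|T^F|}\sum_{s\in T^F}a_s(0)\,\overline{\theta(s)} .
\end{equation}

\begin{proposition}\label{prop:lie}
For every $s\in T^F$, one has $\widehat a_s(\eta)\ll q^c$. The number of $\eta$ with $\widehat a_s(\eta)\ne0$ is $\ll q^r$.
\end{proposition}

\begin{proof}
Apply \eqref{eq:unflie} and Fact \ref{fact:springer} (2) to the group $G_s$. Parseval's identity gives
\[
\widehat a_s(\eta)=\pm\frac{|T^F|}{|\ft^F|}\,\frac{|\fg_s^F|}{|G_s^F|}\;q^{-\nu_{G_s}}\sum_\zeta W_s(\zeta)D_\eta(\zeta).
\]
The two fractions are bounded. The function $D_\eta$ is supported on a bounded number of $G_s$-orbits. By (C), Proposition \ref{prop:W} and \eqref{eq:Deta}, an orbit of dimension $n$ contributes
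\[
\ll q^{-\nu_{G_s}}\cdot q^{n}\cdot q^{c-n/2}\cdot q^{\nu_{G_s}-n/2}=q^c .
\]

If $\widehat a_s(\eta)\ne0$, then $\eta$ has the same image in $\fg^*\git G$ as some point of $\mu(\overline\cX)$. By \eqref{eq:image}, such $\eta$ lie in a subvariety of $\ft^*$ of dimension $r$. Principle (C) gives the second assertion.
\end{proof}

\section{Multiplicity results for the group}\label{sec:group}

Formula \eqref{eq:pair} is the Fourier transform of $a_s(0)$ in the variable $s$, whereas Proposition \ref{prop:lie} concerns the transform of $a_s(\sigma)$ in the variable $\sigma$. In this section we express both through the same coefficients.

\subsection{Layers of a maximal torus}

Consider the affine $G$-variety $\mathcal E:=\fg\sqcup(G\times_H\fg_1)$.

\begin{definition}
A \emph{layer} is a connected component $\Lambda$ of an intersection of stabilizers in $T$ of points of $\mathcal E$. It is a coset of a subtorus $S_\Lambda$, whose Lie algebra we denote by $\fs_\Lambda$.
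\end{definition}

The Frobenius permutes the layers. In characteristic zero, $\mathcal E$ embeds equivariantly in a linear representation of $G$, and this embedding reduces modulo $p$. So the stabilizers are intersections of kernels of weights taken from a fixed finite list. For large $p$, this has three consequences.
\begin{itemize}
\item The number of layers is bounded.
\item Taking Lie algebras commutes with forming these stabilizers and their intersections.
\item Two layers through a common point satisfy $\Lambda'\subset\Lambda$ if and only if $\fs_{\Lambda'}\subset\fs_\Lambda$.
\end{itemize}

Let $s\in T^F$ and $\sigma\in\ft^F$. Intersect all stabilizers that contain $s$ and have $\sigma$ in their Lie algebra, and let $\Lambda(s,\sigma)$ be the component through $s$. It is $F$-stable, and it is the smallest layer $\Lambda$ with $s\in\Lambda$ and $\sigma\in\fs_\Lambda$. By construction,
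\begin{equation}\label{eq:layer}
\parbox{0.82\textwidth}{a point of $\mathcal E$ is fixed by $s$ and infinitesimally by $\sigma$ if and only if it is fixed by $\Lambda(s,\sigma)$.}
\end{equation}
From now on, only $F$-stable layers are considered.

\begin{lemma}\label{lem:mobius}
There are functions $\beta_\Lambda$ on $\Lambda^F$ with the following properties.
\begin{enumerate}
\item[{\rm(1)}] For $s\in T^F$ and $\sigma\in\ft^F$,
\[
a_s(\sigma)=\sum_{\Lambda\ni s,\ \fs_\Lambda\ni\sigma}\beta_\Lambda(s).
\]
\item[{\rm(2)}] Each $\beta_\Lambda$ is a sum of a bounded number of functions, each of which transforms by a character under translation by $S_\Lambda^F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L_\Lambda$ be the connected centralizer of $\Lambda$ in $G$. When $\Lambda_y:=y^{-1}\Lambda y$ lies in $H$, let $L_{\Lambda,y}$ be the connected centralizer of $\Lambda_y$ in $G_1$. The set $\Lambda_y$ is generated by a semisimple element and a torus commuting with it, so it lies in a maximal torus of $G_1$. Hence $L_{\Lambda,y}$ is reductive of maximal rank and contains $\Lambda_y$ in its centre. For $z\in\Lambda^F$, put
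\[
A_\Lambda(z):=\frac{|T^F|}{|L_\Lambda^F|}\sum_{X}Q_T^{L_\Lambda}(X)\sum_{y\in G^F/H^F,\ \Lambda_y\subset H,\ X_y\in\fh}\Psi_{L_{\Lambda,y}}(z_y,X_y),
\]
where $X$ runs over the nilpotent elements of $\fl_\Lambda^F$.

Take $\Lambda=\Lambda(s,\sigma)$ and apply \eqref{eq:layer} three times.
\begin{itemize}
\item The points of $\fg$ show that $(G_s)_\sigma=L_\Lambda$.
\item The points $[y,0]$ show that $s_y\in H$ and $\sigma_y\in\fh$ if and only if $\Lambda_y\subset H$.
\item For such $y$, the points $[y,Z]$ with $Z\in\fg_1$ show that $(G_{1,s_y})_{\sigma_y}=L_{\Lambda,y}$.
\end{itemize}
Also $(\sigma+X)_y\in\fh$ if and only if $\sigma_y\in\fh$ and $X_y\in\fh$. Substituting \eqref{eq:Phis} and \eqref{eq:phis} in \eqref{eq:as}, we get
\[
a_s(\sigma)=A_{\Lambda(s,\sigma)}(s).
\]
Define the $\beta_\Lambda$ by descending induction on $\Lambda$, through the relations
\[
\sum_{\Lambda'\supset\Lambda}\beta_{\Lambda'}(z)=A_\Lambda(z)\qquad(z\in\Lambda^F).
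\]
Then (1) follows from the minimality of $\Lambda(s,\sigma)$.

It suffices to prove (2) for the $A_\Lambda$, because the property passes to smaller layers by restriction. By \eqref{eq:PsiL}, $A_\Lambda$ is a linear combination of functions $z\mapsto\theta_j(x^{-1}z_yx)$. Such a function transforms by the pull-back of $\theta_j$ along the homomorphism
\[
S_\Lambda\to T_j,\qquad u\mapsto x^{-1}u_yx .
\]
We count these homomorphisms. Two conjugate homomorphisms into a maximal torus differ by an element of the Weyl group. So the maps $u\mapsto u_y$ from $S_\Lambda$ to $H$, which are all conjugate in $G$, fall into at most $|W_G|$ classes under $H$. Each class is $G_1$-conjugate to at most $|W_{G_1}|$ homomorphisms into $T_j$. Thus a bounded number of characters occur.
\end{proof}

\subsection{Estimate for Deligne--Lusztig characters}

\begin{theorem}\label{thm:DL}
For every $F$-stable maximal torus $T\subset G$, one has $\langle\Theta,R_T^G(\theta)\rangle\ll q^c$. The number of characters $\theta$ of $T^F$ for which this pairing is nonzero is $\ll q^r$.
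\end{theorem}

\begin{proof}
Fix $s\in T^F$. Lemma \ref{lem:mobius} (1) gives
\begin{equation}\label{eq:ahat}
\widehat a_s(\eta)=\sum_{\Lambda\ni s,\ \eta\in\fs_\Lambda^\perp}q^{-\codim\Lambda}\,\beta_\Lambda(s).
\end{equation}
The subspaces $\fs_\Lambda^\perp$ for $\Lambda\ni s$ are distinct and bounded in number, and $q$ is large. Therefore at least half of the $q^{\codim\Lambda}$ rational points $\eta$ of $\fs_\Lambda^\perp$ lie in $\fs_{\Lambda'}^\perp$ only for the layers $\Lambda'\subset\Lambda$ through $s$. At these points,
\begin{equation}\label{eq:generic}
\widehat a_s(\eta)=\sum_{s\in\Lambda'\subset\Lambda}q^{-\codim\Lambda'}\beta_{\Lambda'}(s).
\end{equation}
By Proposition \ref{prop:lie} and induction on $\dim\Lambda$, we obtain
\begin{equation}\label{eq:beta}
\beta_\Lambda(s)\ll q^{\,c+\codim\Lambda}.
\end{equation}

Now choose $\Lambda\ni s$ of largest codimension with $\beta_\Lambda(s)\ne0$, if there is one. Then \eqref{eq:generic} has exactly one nonzero term. So $\widehat a_s$ is nonzero at $\frac12q^{\codim\Lambda}$ points at least. Since $q$ is large, Proposition \ref{prop:lie} forces $\codim\Lambda\le r$. As $s$ was arbitrary,
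\begin{equation}\label{eq:vanish}
\beta_\Lambda=0\qquad\text{whenever }\codim\Lambda>r .
\end{equation}

By \eqref{eq:pair} and Lemma \ref{lem:mobius} (1) with $\sigma=0$,
\[
\langle\Theta,R_T^G(\theta)\rangle=\sum_\Lambda\frac1{|T^F|}\sum_{s\in\Lambda^F}\beta_\Lambda(s)\overline{\theta(s)} .
\]
One has $|\Lambda^F|/|T^F|\asymp q^{-\codim\Lambda}$, so each term is $\ll q^c$ by \eqref{eq:beta}. By Lemma \ref{lem:mobius} (2), the term of $\Lambda$ vanishes unless $\theta|_{S_\Lambda^F}$ belongs to a set of bounded size. This leaves $\ll q^{\codim\Lambda}$ characters $\theta$. In view of \eqref{eq:vanish}, the total number is $\ll q^r$.
\end{proof}

\section{Proof of Theorems \ref{thm:rest}--\ref{thm:main}}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:main}}

\noindent{\bf Upper bounds for $m(M)$ and $k(M)$.}
Let $\pi$ be an irreducible constituent of $M$. Let $\Psi_\pi$ be its majorant, given by Lemma \ref{lem:major} for the group $G$. By positivity,
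\[
0<\langle M,\pi\rangle\le\langle\Theta,\Psi_\pi\rangle .
\]
The right-hand side is $\ll q^c$ by Theorem \ref{thm:DL}. Hence $m(M)\ll q^c$.

The same inequality shows that $\langle\Theta,R_T^G(\theta)\rangle\ne0$ for some pair $(T,\theta)$ in the geometric conjugacy class attached to $\pi$. The number of $G^F$-classes of tori is bounded, so Theorem \ref{thm:DL} leaves $\ll q^r$ possible Lusztig series. Each has bounded size. Hence $k(M)\ll q^r$.

\smallskip\noindent{\bf Upper bound for $b(M)$.}
Choose $e\in\OO(\pi)^F$ such that $\pi$ occurs in $\Gamma_e$. By Frobenius reciprocity, \eqref{eq:PhiTheta} and Proposition \ref{prop:W} with $s=1$,
\[
0<\langle\Theta,\Gamma_e\rangle=\sum_{\zeta\in(e+\fg(\ge-1))^F}W_1(\zeta).
\]
So $e+\fg(\ge-1)$ meets $\mu(\overline\cX)$. The latter set is stable under $G$ and under scaling, so (A1) gives
\begin{equation}\label{eq:wfpi}
\OO(\pi)\subset\overline{\mu(\cX)} .
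\end{equation}
By \eqref{eq:image}, $\dim\OO(\pi)\le2d$. Fact \ref{fact:wf} (2) now gives $b(M)\ll q^d$.

\smallskip\noindent{\bf Lower bounds.}
By Fact \ref{fact:wf} (2),
\[
\dim M=[G^F:H^F]\,\Pi(1)\asymp q^{\dim G/H+\frac12\dim\OO}=q^{\frac12\dim\cX}=q^{c+r+d}.
\]
Together with \eqref{eq:key} and the three upper bounds, this gives the three lower bounds.

For the last assertion, consider the constituents of multiplicity less than $\varepsilon q^c$ or of degree less than $\varepsilon q^d$. They contribute $\ll\varepsilon q^{c+r+d}$ to $\dim M$, which is at most half of it for a small fixed $\varepsilon$. Each remaining constituent contributes $\ll q^{c+d}$, so there are $\gg q^r$ of them. Decreasing $\varepsilon$ if necessary completes the proof. \qed

\subsection{Proof of Theorems \ref{thm:rest}, \ref{thm:dist} and \ref{thm:tensor}}

We return to the notation $G\supset G'$ of the introduction. Theorem \ref{thm:rest} is the case $(G_1,H,G_2)=(G,G',G')$ of Theorem \ref{thm:main}.

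\begin{proof}[Proof of Theorem \ref{thm:dist}]
Write $Q=Q_{G/H}=LU$, and let $\OO_Q$ be its Richardson orbit, of dimension $\dim G/L$. The moment map $T^*(G/Q)\to\overline{\OO_Q}$ is generically finite. So the two varieties have the same exponents for $G'$, and the first of them is the complexity $c$ of $G/Q$.

Apply Theorem \ref{thm:main} to the trivial representation and the triple $(H_0,H_0,G)$, where $H_0$ is the identity component of $H$. Here $\cX=T^*(G/H_0)$ and $\mu(\cX)=G\cdot\fh^\perp$, so $2d=\dim G/L$. The closed set $G\cdot(\mathfrak z(\fl)+\mathfrak u)$ contains $\mu(\cX)$, and its nilpotent elements form $\overline{\OO_Q}$. By \eqref{eq:wfpi}, every $\Pi\in\Irr(G^F)_H$ satisfies $\OO(\Pi)\subset\overline{\OO_Q}$. Theorem \ref{thm:rest} and Corollary \ref{cor:mono} give $m(\Pi|_{G'^F})\ll q^c$.

For the lower bound, note that $\CC[G^F/H^F]$ is a subrepresentation of $\CC[G^F/H_0^F]$ whose dimension is smaller by a bounded factor. The upper bounds for $m$ and $k$ in Theorem \ref{thm:main} show that it has a constituent $\Pi$ of degree $\gg q^d$. Since $q$ is large, Fact \ref{fact:wf} (2) forces $\OO(\Pi)=\OO_Q$. Theorem \ref{thm:rest} then gives $m(\Pi|_{G'^F})\gg q^c$.
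\end{proof}

The wave front set of $\Pi_1\boxtimes\Pi_2$ is $\OO(\Pi_1)\times\OO(\Pi_2)$. So Theorem \ref{thm:tensor} follows from Theorems \ref{thm:rest} and \ref{thm:dist}, applied to $G\times G$, its diagonal subgroup, and $H_1\times H_2$. \qed

\section{Examples and some perspectives}\label{sec:ex}

\begin{example}[Symmetric triples]
Let $G$ be simple, and let $H$ and $G'$ be symmetric subgroups. By Theorem \ref{thm:dist}, the triples with bounded multiplicities over finite fields are exactly those classified by Kobayashi \cite[Thm.~7.2]{K22a}. Outside his table we obtain the rate of growth.

For instance, take $(G,H,G')=(SL_3,GL_2,SO_3)$. Then $B_{G/H}$ is a Borel subgroup of $G$, and the complexity is $3-2=1$. The largest multiplicity is therefore $\asymp q$. For the compact form, the multiplicities computed in \cite[Ex.~9.5]{K22a} grow linearly in the highest weight.
\end{example}

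\begin{example}[Minimal representations]
Every symmetric subgroup of a simple group acts coisotropically on the minimal nilpotent orbit \cite{K22b}. So a representation of $G^F$ whose wave front set is the minimal orbit has bounded multiplicities on every connected symmetric subgroup.
\end{example}

\begin{example}[Largest multiplicity in a tensor product]
Let $G$ be semisimple. The double flag variety $G/B\times G/B$ has complexity $\nu_G-\operatorname{rank}G$. By Theorem \ref{thm:tensor} and Corollary \ref{cor:mono}, the largest multiplicity in a tensor product of two irreducible representations of $G^F$ is $\asymp q^{\nu_G-\operatorname{rank}G}$. This order is attained by \emph{every} pair with regular wave front sets. For $SL_n$ the exponent is $\frac12(n-1)(n-2)$, in agreement with \cite{HLR11}.
\end{example}

\begin{example}[Restrictions of bounded length]
By Theorem \ref{thm:main}, the restriction $\Pi|_{G'^F}$ has length $\asymp q^{c+r}$, and its endomorphism algebra has dimension $\asymp q^{2c+r}$. A general $G'$-orbit in $\OO(\Pi)$ has codimension $2c+r$. So the length is bounded exactly when $G'$ has an open orbit in $\OO(\Pi)$. In particular, for large $p$ this condition is necessary for the restriction to be irreducible.
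\end{example}

\begin{example}[Homogeneous spaces]
Let $H\subset G$ be connected and reductive, and let $c$ and $r$ be the complexity and the rank of $G/H$. Then $|\Irr(G^F)_H|\asymp q^r$. A positive proportion of these representations occur in $\CC[G^F/H^F]$ with multiplicity $\asymp q^c$, and none occurs with multiplicity of larger order.
\end{example}

Two cases remain outside our results. The first is small characteristic, since Theorem \ref{thm:geom} is proved over $\CC$ and then reduced modulo $p$. The second is induction from non-reductive subgroups, which \cite{K22a} treats for real groups. For such subgroups the variety $\cY$ need not be affine, and the argument of Section \ref{sec:geom} does not apply.

\end{document}
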